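\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Hdim}{H.dim}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\SL}{\mathrm{SL}_2\R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nonergodic directions on Diophantine surfaces]{Nonergodic directions on Diophantine translation surfaces of any genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give Diophantine conditions under which the nonergodic directions of an individual translation surface, of any genus, have Hausdorff dimension $1/2$. They apply to almost every right-angled polygon that is not a rectangle, including explicit algebraic ones of every shape. They also apply to every surface with algebraic periods and dense orbit in a stratum of genus at least four having a double zero. The proof uses a polynomial bound for closed geodesics through a point, uniform over all surfaces of a given genus.
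\end{abstract}

\maketitle

\section{Introduction}

A rational polygon $Q$ unfolds to a translation surface, on which billiard trajectories become straight lines. For a translation surface $X$, let $\NE(X)$ be the set of directions in which the straight-line flow is not ergodic with respect to area. We write $\NE(Q)$ when $X$ is the unfolding of $Q$. This set has measure zero \cite{KMS} and Hausdorff dimension at most $1/2$ \cite{Ma}. Cheung \cite{Ch} showed that a rectangle with a wall of Diophantine length attains the bound. He asked for number-theoretic conditions that force dimension $1/2$ in general rational billiards. We give such conditions in every genus.

Let $Q$ be a simple polygon with horizontal and vertical sides and $q\ge1$ reflex corners. It has $q+2$ sides of each kind, and the length of the last one is determined by the others. Let $a_1,\dots,a_{q+1}$ and $b_1,\dots,b_{q+1}$ be the other horizontal and vertical lengths.

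\begin{theorem}\label{T1}
Suppose there are $c,\kappa>0$ such that
\begin{equation}\label{E:ab}
 \Big|\sum n_{ij}a_ib_j\Big|\ge c\,(\max|n_{ij}|)^{-\kappa}
\end{equation}
for every nonzero integer matrix $(n_{ij})$. Then $\Hdim\NE(Q)=1/2$.
\end{theorem}

Condition \eqref{E:ab} holds for almost every choice of lengths. By Liouville's inequality it also holds whenever the products $a_ib_j$ are algebraic and linearly independent over $\Q$. For example, the lengths may be rational multiples of square roots of distinct primes.

For a general surface $X$, let $z_1,\dots,z_d\in\R^2$ be the periods of an integral basis of homology relative to the zeros. We call $X$ \emph{Diophantine} if there are $c,\kappa>0$ such that, for all integers $n_{ij}$,
\begin{equation}\label{E:dio}
 \sum n_{ij}\,z_i\times z_j\ne0\quad\Longrightarrow\quad
 \Big|\sum n_{ij}\,z_i\times z_j\Big|\ge c\,(\max|n_{ij}|)^{-\kappa}.
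\end{equation}
Exact relations are allowed, so every surface with algebraic periods is Diophantine. This includes the unfolding of every rational triangle.

\begin{theorem}\label{T2}
Let $\mathcal C$ be a connected component of a stratum having a zero of order two, other than the hyperelliptic component of $\cH(2,2)$. If $X$ is Diophantine and its $\mathrm{GL}_2^+\R$-orbit is dense in $\mathcal C$, then $\Hdim\NE(X)=1/2$.
\end{theorem}

Strata of genus $g$ correspond to partitions of $2g-2$, so the proportion having a double zero tends to $1$ as $g\to\infty$. Billiards with arbitrary rational angles are discussed at the end of Section~\ref{S:exist}.

The arithmetic cannot be ignored. For Cheung's tables, Boshernitzan showed in the appendix to \cite{Ch} that a residual set of parameters gives dimension $0$. Cheung, Hubert and Masur \cite{CHM} found the exact condition separating dimension $0$ from dimension $1/2$, and Wei \cite{W1} extended it to other slits. Wei and Yang \cite{WY} studied eigenform loci. In another direction, non-uniquely ergodic directions have dimension $1/2$ on almost every surface in $\cH(2)$ \cite{AC}, in the hyperelliptic components \cite{CaM}, and in $\cH(g-1,g-1)$ when $g$ is even or $g=3$ \cite{W2}. Results of this last kind do not identify any particular surface. To our knowledge, each particular surface previously known to attain $1/2$ has genus two or covers a surface of genus at most two.

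Both theorems follow from one criterion. Throughout, closed geodesics avoid the zeros, and we use the same letter for a segment or closed geodesic and for its holonomy vector. A closed geodesic has \emph{margin} $h$ if it is the core of an embedded open cylinder with area $h$ on each side.

Take a torus $T=\R^2/\Lambda$ with an embedded slit of holonomy $s$, and a translation surface $Y$ with a closed geodesic $\gamma$ of the same holonomy. Cut along both and glue crosswise. The ends of the slit meet at a double zero. If the result is $X$, we call $T$ a \emph{handle} of $X$ with \emph{slit} $s$. Its margin is that of $\gamma$. The handle is \emph{irrational} if no nonzero vector of $\Lambda$ is parallel to $s$.

\begin{lemma}[Irrational handles exist]\label{L:exist}
The surfaces in Theorems~\ref{T1} and~\ref{T2} are Diophantine and have irrational handles.
\end{lemma}

\begin{theorem}\label{T3}
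If $X$ is Diophantine and has an irrational handle, then $\Hdim\NE(X)=1/2$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Combine Lemma~\ref{L:exist} with Theorem~\ref{T3}.
\end{proof}

\noindent\emph{Closed geodesics through a point.}
We obtain nonergodic directions from sequences of handles, each nearly equal in measure to the one before. A handle can be replaced at those times at which the horocycle flow fixing $s$ gives $T$ a short vector. These times are sparse, and we have no control over the shape of $Y$ when they occur. It may be very degenerate, or very close to a smaller orbit closure. What survives is the cylinder around $\gamma$, and this turns out to be enough.

\begin{theorem}\label{T4}
Given $g$ and an even integer $D\ge2$, there are $n=n(g)$ and constants $c,C>0$, depending on $g$ and $D$, with the following property. Let $Z$ have genus at most $g$ and area at most $1$. Let $s_0$ be a closed geodesic through a point $p$, with length $1$ and margin $h\le1/2$. Then there are closed geodesics $s_1,\dots,s_r$ through $p$, vectors $\xi_0,\dots,\xi_r\in\Z^n$, and a linear map $\phi:\R^n\to\R^2$ such that
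\begin{itemize}
\item[(i)] $s_1,\dots,s_r$ are not parallel to $s_0$, and have length at most $h^{-C}$ and margin $ch$;
\item[(ii)] $\phi(\xi_a)=s_a$, and the entries of $\xi_a$ are bounded by $h^{-C}$, for $0\le a\le r$;
\item[(iii)] every homogeneous polynomial of degree $D$ that vanishes at $\xi_1,\dots,\xi_r$ vanishes at $\xi_0$.
\end{itemize}
\end{theorem}

Part (i) supplies new handles. Part (iii) shows that one of them inherits the Diophantine properties of the old one.

\begin{remark}
The method needs a cylinder on both sides of the handle, and hence a double zero. It does not treat strata without one, such as the principal stratum. Nor does it decide whether a dimension other than $0$ or $1/2$ can occur.
\end{remark}

\noindent\emph{Outline.}
Section~\ref{S:tree} builds a tree of handles and computes the dimension of its limit set, following the scheme of \cite{Ch}. Section~\ref{S:dio} proves Theorem~\ref{T3} assuming Theorem~\ref{T4}, which is proved in Section~\ref{S:geod}. Lemma~\ref{L:exist} is proved in Section~\ref{S:exist}.

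\section{A tree of handles}\label{S:tree}

We first explain how to replace one handle by another. We then show that a tree of such replacements with enough branching gives dimension close to $1/2$. We normalize $X$ to have area $1$.

\subsection{Exchange of handles}
Let $T=\R^2/\Lambda$ be a handle with slit $s$ and margin $h$. Let $v\in\Lambda$ be primitive, with $0<|v\times s|<\area(T)$. The closed geodesics of $T$ in direction $v$ that miss the slit fill a cylinder $K$. The rest of the handle is a parallelogram $P$ with sides $v$ and $s$. If $u$ is a suitably oriented saddle connection crossing $K$, then
\[ \Lambda=\Z v+\Z(u+s). \]

Remove $K$ from $X$ and glue the two $v$-sides of $P$ to each other. The resulting surface $Z_v$ is $Y$ with a cylinder of area $|v\times s|$ inserted along $\gamma$. The seam is a segment $\sigma$ with holonomy $v$ and regular endpoints, and $X$ is recovered by gluing $K$ into a slit along $\sigma$. The midpoint $p$ of $\sigma$ lies on a closed geodesic with holonomy $s$ and margin $h$.

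\begin{lemma}[Exchange]\label{L:exch}
Let $s'$ be a closed geodesic of $Z_v$ through $p$ with margin $2h'$, where $0<|v\times s'|\le2h'$. Then $X$ has a handle $T'=\R^2/\Lambda'$ with slit $s'$ and margin $h'$ such that
\[ \Lambda'=\Z v+\Z(u\pm s'),\qquad \area(T\triangle T')\le|v\times s|+|v\times s'|. \]
\end{lemma}

\begin{proof}
The closed geodesics parallel to $s'$ that meet $\sigma$ fill a cylinder of area $|v\times s'|$. Cutting it along $\sigma$ gives a parallelogram $P'$. Put $T'=K\cup P'$. A cylinder of area at least $h'$ remains on each side of $P'$.
\end{proof}

This is a version of the changes of splitting used in genus two in \cite{Mc} and \cite{CM}.

\subsection{Definition of the tree}
To a handle with slit $s$ we attach the coordinates
\[ x(z)=\frac{z\cdot s}{|s|^2},\qquad y(z)=s\times z,\qquad x_\tau=x-\tau y\quad(\tau\in\R). \]
The map $(x_\tau,y)$ belongs to $\SL$ and sends $s$ to $(1,0)$. Put $\|z\|_\tau=\max(|x_\tau(z)|,|y(z)|)$. The \emph{time} of $z$ is $\tau(z)=x(z)/y(z)$. The angle from $s$ to $z$ has cotangent $\tau(z)|s|^2$.

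Fix $\delta\in(0,1)$ and set
\[ \ell_j=(1+\delta)^j,\qquad N_j=e^{\ell_j},\qquad h_j=e^{-j^2},\qquad \eps_j=e^{-j^3}. \]
Fix an irrational handle, the \emph{root}, and let $A$ be its area. We assign it level $j_0$. In Sections~\ref{S:tree} and~\ref{S:dio}, $j_0$ is assumed large in terms of $X$, the root and $\delta$. In particular the root has margin $h_{j_0}$.

\begin{definition}[Children of a handle]\label{D:child}
A \emph{child} of a handle of level $j$ is a handle given by Lemma~\ref{L:exch}, where
\begin{itemize}
\item[(i)] $\eps_j^3\le|y(v)|\le\eps_j$ and $N_j\le\tau(v)\le2N_j$;
\item[(ii)] $s'$ is parallel to neither $s$ nor $v$, has margin $2h_{j+1}$ in $Z_v$, and satisfies $\|s'\|_{\tau(v)}\le\eps_j^{-1/2}$.
\end{itemize}
The child has level $j+1$.
\end{definition}

These conditions give $|v\times s'|\le\eps_j^{1/2}$. So the lemma applies, the child has margin $h_{j+1}$, and
\begin{equation}\label{E:area}
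 \area(T\triangle T')\le2\eps_j^{1/2}.
\end{equation}
Hence all descendants of the root have area between $A/2$ and $(1+A)/2$.

The geodesic $s'$ crosses the cylinder around $s$, so $h_j\le|y(s')|\le\eps_j^{-1/2}$. It follows that
\begin{equation}\label{E:size}
 |\tau(s')-\tau(v)|\le\eps_j^{-1},\qquad \tfrac12N_jh_j\le\frac{|s'|}{|s|}\le N_j\eps_j^{-1}.
\end{equation}
A slit of level $j$ therefore satisfies
\begin{equation}\label{E:len}
 \log|s|=(\ell_j-\ell_{j_0})/\delta+O(j^4).
\end{equation}

\subsection{Dimension of the limit set}

\begin{proposition}[Enough children]\label{P:dim}
Consider a family of handles containing the root. Suppose every member of level $j$ has at least $m_j=N_j\eps_j^5$ children in the family, whose times $\tau(s')$ are pairwise at least $1$ apart. Then $\Hdim\NE(X)\ge1/(2+\delta)$.
\end{proposition}

\begin{proof}
To a member of level $j$ associate the closed interval of directions within $4/(N_j|s|^2)$ of its slit. By \eqref{E:size}, the slits of its children make angles at most $2/(N_j|s|^2)$ with $s$. Their mutual angles are at least a constant times $(N_j|s|)^{-2}$, while their own intervals have length $o((N_j|s|)^{-2})$. So the intervals are nested. By \eqref{E:len}, the intervals of children are separated by gaps of length at least
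\[ d_j=\exp(-2\ell_j-2\ell_j/\delta-O(j^4)). \]
By \cite[Example 4.6]{Fa}, the limit set has dimension at least
\[ \liminf_{j\to\infty}\frac{\log(m_{j_0}\cdots m_{j-1})}{-\log(m_jd_j)}=\frac{1/\delta}{1+2/\delta}=\frac1{2+\delta}. \]

Let $\theta$ be the limit direction of a chain of handles $T_j$ with slits $s_j$. By the criterion of Masur and Smillie \cite[Theorem 2.1]{MS}, $\theta$ is nonergodic if three conditions hold: the areas of the $T_j$ stay away from $0$ and $1$; $\sum\area(T_j\triangle T_{j+1})<\infty$; and the component of $s_j$ perpendicular to $\theta$ tends to $0$. The first two follow from \eqref{E:area}. The component in the third is at most $4/(N_j|s_j|)$.
\end{proof}

\section{Inheritance of the Diophantine condition}\label{S:dio}

A handle may have no children if its slit is very nearly parallel to a short lattice vector. We say that a handle is \emph{$(H,\eta)$-resonant at time $\tau$} if some nonzero $z\in\Lambda$ satisfies
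\[ |x_\tau(z)|\le H,\qquad|y(z)|\le\eta. \]
We need to exclude resonances with $\eta$ about $1/N_j$. Condition \eqref{E:dio} excludes only much smaller values of $\eta$. The remedy is to pass that weak bound from parent to child until $N_j$ has grown enough for it to be useful.

Let $\kappa$ be the exponent in \eqref{E:dio}, and let $B$ be the constant of Lemma~\ref{L:quad} below, which depends only on the genus. Put $E=3\kappa/\delta$ and $G=18B$. Choose $k$ with $(k+1)E(1+\delta)^{-k}\le1/2$, and set
\[ H_{j,i}=\eps_j^{-G^{k+1-i}},\qquad \eta_{j,i}=\exp\big(-(i+1)E\ell_{j-i}\big)\qquad(0\le i\le k). \]
Thus $\log H_{j,i}=O(j^3)$, while $-\log\eta_{j,i}$ grows exponentially with $j$. The choice of $k$ gives $\eta_{j,k}\ge N_j^{-1/2}$.

\begin{definition}[Normal handles]
A handle of level $j$ is \emph{normal} if it is irrational and, for each $0\le i\le k$, it is not $(H_{j,i},\eta_{j,i})$-resonant at time $0$.
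\end{definition}

These play the role of the normal slits of \cite{Ch}.

\begin{proposition}[Normal handles have normal children]\label{P:normal}
A normal handle of level $j$ has at least $N_j\eps_j^5$ normal children whose times are pairwise at least $1$ apart.
\end{proposition}

\begin{lemma}[The weak bound]\label{L:weak}
The root is normal. No irrational handle of level $j$ is $(H_{j,0},\eta_{j,0})$-resonant at time $0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T3} assuming Proposition~\ref{P:normal} and Lemma~\ref{L:weak}]
Apply Proposition~\ref{P:dim} to the normal handles and let $\delta\to0$. The upper bound is Masur's theorem \cite{Ma}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:weak}]
Let $z\in\Lambda$ be primitive, with $|x(z)|\le H$ and $|y(z)|<A/2$, where $H\ge1$. Then $|z|=O(H|s|)$. Moreover $z$ is the holonomy of a closed geodesic of $T$ missing the slit, which is a closed geodesic of $X$. The homology class of a closed geodesic or saddle connection of $X$ has coordinates bounded by a constant times its length. Since $y(z)=s\times z\ne0$, condition \eqref{E:dio} gives
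\[ |y(z)|\ge c'(H|s|^2)^{-\kappa}. \]
For $H=H_{j,0}$, by \eqref{E:len}, this is at least $\exp(-2\kappa\ell_j/\delta-O(j^4))>\eta_{j,0}$. For the root $|s|$ is fixed, so the bound is $\exp(-O(j_0^3))$, which exceeds every $\eta_{j_0,i}$.
\end{proof}

For the rest of this section we fix a normal handle of level $j$, and write $N=N_j$ and $\eps=\eps_j$.

\subsection{Choice of the lattice vector}
The next lemma is the usual nondivergence argument for the horocycle flow on lattices.

\begin{lemma}[Resonant times are rare]\label{L:rare}
Let $H\ge4$ and $4H^2\eta<A$. Suppose no nonzero $z\in\Lambda$ with $|y(z)|\le\eta$ satisfies $|x_\tau(z)|\le H^2$ for all $\tau\in[0,2N]$. Then the times in $[0,2N]$ at which the handle is $(2H,\eta)$-resonant have measure at most $16N/H$.
\end{lemma}

\begin{proof}
For each primitive pair $\pm z$ with $|y(z)|\le\eta$, let $J_z$ be the set of $\tau\in[0,2N]$ with $|x_\tau(z)|\le H^2$. These intervals are disjoint, since otherwise $0<|z\times z'|\le2H^2\eta<\area(T)$.

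Suppose $|x_\tau(z)|\le2H$ somewhere in $J_z$. As $J_z\ne[0,2N]$, we have $y(z)\ne0$ and $|J_z|\ge(H^2-2H)/|y(z)|$. The part of $J_z$ where $|x_\tau(z)|\le2H$ has length at most $4H/|y(z)|\le8|J_z|/H$. Now sum over $z$.
\end{proof}

\begin{lemma}[Many lattice vectors]\label{L:many}
There are at least $N\eps^5$ primitive vectors $v\in\Lambda$ satisfying Definition~\ref{D:child}(i), with times pairwise at least $\eps^{-4}$ apart, such that the handle is not $(H_{j,i}^{1/2},\eta_{j,i})$-resonant at time $\tau(v)$ for any $0\le i<k$.
\end{lemma}

\begin{proof}
By normality, Lemma~\ref{L:rare} applies to each pair $(H,\eta)=(H_{j,i}^{1/2},\eta_{j,i})$. It also applies to $(\eps^{-1},\eps^3)$. Indeed, a vector violating the hypothesis would have $|x|\le\eps^{-2}\le H_{j,k}$ and $|y|\le\eps^{-2}/N\le\eta_{j,k}$.

Discard the resonant times for all these pairs, a set of measure $O(\eps N)$. Among the remaining times in $[5N/4,7N/4]$, choose at least $N\eps^5$ that are pairwise $3\eps^{-4}$ apart.

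Let $\tau$ be one of them. Minkowski's theorem gives a primitive $v$ with $|x_\tau(v)|\le\eps^{-1}$ and $|y(v)|\le\eps$. Since $\tau$ was not discarded, $|y(v)|>\eps^3$, and so $|\tau(v)-\tau|\le\eps^{-4}$. If $|y(z)|\le\eta_{j,i}$, then $x_\tau(z)$ and $x_{\tau(v)}(z)$ differ by less than $1$. An $(H_{j,i}^{1/2},\eta_{j,i})$-resonance at $\tau(v)$ would thus have caused $\tau$ to be discarded.
\end{proof}

\subsection{Choice of the closed geodesic}
Fix one of these vectors $v$ and put $\tau=\tau(v)$. Write $\Lambda=\Z v+\Z(u+s)$ as before. Adding a multiple of $v$ to $u$, we may assume $|y(u)|\le\eps$. Call a vector $t\in\R^2$ \emph{$(H,\eta)$-rational} if
\[ |(mv+m'u)\times t|\le\eta\quad\text{for some integers }(m,m')\ne(0,0)\text{ with }|m|,|m'|\le H. \]
This lets us compare a parent and its children in the same basis.

\begin{lemma}[Comparison]\label{L:comp}
Let $\eta\le1\le H$.
\begin{itemize}
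\item[(a)] If $s$ is $(H,\eta)$-rational, the parent is $(H\eps^{-3},\eta)$-resonant at time $\tau$.
\item[(b)] If a child obtained from $v$ is $(H,\eta)$-resonant at time $0$, in its own coordinates, then its slit $s'$ is $(H\eps^{-4},\eta)$-rational.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The vector $z=mv+m'(u+s)$ has $|y(z)|\le\eta$ and $|x_\tau(z)|=|m'|\area(T)/|y(v)|$.

(b) Let $z=mv+m'(u\pm s')$ be the resonant vector. Then $|(mv+m'u)\times s'|=|z\times s'|\le\eta$, and it remains to bound $m$ and $m'$. Write $z=\alpha s'+\beta\nu$, where $\nu\perp s'$ and $|\nu|=1/|s'|$. Resonance means $|\alpha|\le H$ and $|\beta|\le\eta$. By \eqref{E:size}, $\|\nu\|_\tau\le5/h_j\le\eps^{-1/2}$. Hence $\|z\|_\tau\le2H\eps^{-1/2}$, and
\[ |m'|=\frac{|v\times z|}{\area(T')}\le H,\qquad |m|=\frac{|y(z)-m'y(u\pm s')|}{|y(v)|}\le H\eps^{-4}.\qedhere \]
\end{proof}

The next lemma says that having rational slope is a quadratic condition on a homology class. It is essential that the conclusion is linear in $\eta$. We take $n$ as in Theorem~\ref{T4}.

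\begin{lemma}[Rational slopes lie on a quadric]\label{L:quad}
There is $B=B(n)\ge1$ with the following property. Let $\phi:\R^n\to\R^2$ be linear, $H\ge2$ and $\eta\ge0$. Let $S\subset\Z^n$ and $\xi_0\in\Z^n$, with all entries bounded by $H$. Suppose $\phi(\xi)$ is $(H,\eta)$-rational for every $\xi\in S$, but $\phi(\xi_0)$ is not $(H^B,\eta H^B)$-rational. Then some quadratic form vanishes on $S$ and not at $\xi_0$.
\end{lemma}

\begin{proof}
Put $\psi(\xi)=(v\times\phi(\xi),\,u\times\phi(\xi))$. For each $\xi\in S$ there is a nonzero $w_\xi\in\Z^2$, with entries bounded by $H$, such that $|w_\xi\cdot\psi(\xi)|\le\eta$. Let $U$ be the space of linear maps $\psi':\R^n\to\R^2$ with
\[ w_\xi\cdot\psi'(\xi)=0\qquad\text{for all }\xi\in S. \]
These are linear equations in $2n$ unknowns, with integer coefficients bounded by $H^2$. Apply Cramer's rule to a maximal independent subsystem. For some $B'=B'(n)$, the space $U$ is spanned by integer matrices with entries bounded by $H^{B'}$, and it contains a matrix within $\eta H^{B'}$ of $\psi$.

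For $\psi_1,\psi_2\in U$, the quadratic form $\psi_1(\xi)\times\psi_2(\xi)$ vanishes on $S$, since both factors are orthogonal to $w_\xi$. Suppose all these forms vanish at $\xi_0$. Then the vectors $\psi'(\xi_0)$, $\psi'\in U$, lie on one line. They are therefore orthogonal to a nonzero integer vector $w$ with entries bounded by $nH^{B'+1}$. For $B$ large these entries are at most $H^B$, and $|w\cdot\psi(\xi_0)|\le\eta H^B$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:normal}]
By Lemma~\ref{L:many} and \eqref{E:size}, it suffices to find one normal child for each $v$. Apply Theorem~\ref{T4} to $Z_v$ in the coordinates $(x_\tau,y)$, with $s_0=s$, $h=h_j$ and $D=2k+2$. As $j$ is large, $h_j^{-C}\le\eps^{-1/2}$ and $ch_j\ge2h_{j+1}$. So each $s_a$ with $a\ge1$ that is not parallel to $v$ defines a child.

For $0\le i<k$ put $H=H_{j+1,i+1}\eps^{-4}$. Let $S_i$ be the set of $\xi_a$, $a\ge1$, for which $s_a$ is $(H,\eta_{j+1,i+1})$-rational. Since $\eps_{j+1}\ge\eps^2$, we have $H\le\eps^{-6G^{k-i}}$. Hence
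\[ H^B\eps^{-3}\le\eps^{-9BG^{k-i}}=H_{j,i}^{1/2},\qquad
 \eta_{j+1,i+1}H^B=\eta_{j,i}\,e^{-E\ell_{j-i}}H^B\le\eta_{j,i}. \]
By Lemmas~\ref{L:many} and~\ref{L:comp}(a), $s$ is not $(H^B,\eta_{j+1,i+1}H^B)$-rational. Lemma~\ref{L:quad} gives a quadratic form $q_i$ that vanishes on $S_i$ and not at $\xi_0$.

Let $S_k$ be the set of $\xi_a$ for which $s_a$ is exactly parallel to a nonzero vector of $\Z v+\Z u$. The parent is irrational. So Lemma~\ref{L:quad}, with $\eta=0$ and $H$ sufficiently large, gives a form $q_k$ that vanishes on $S_k$ and not at $\xi_0$.

The product $q_0\cdots q_k$ has degree $D$ and does not vanish at $\xi_0$. By Theorem~\ref{T4}(iii), some $\xi_a$ with $a\ge1$ lies in none of the sets $S_i$. Since $\xi_a\notin S_k$, the geodesic $s_a$ defines a child, and this child is irrational. By Lemma~\ref{L:comp}(b) the child is not $(H_{j+1,i},\eta_{j+1,i})$-resonant at time $0$ for $1\le i\le k$. The case $i=0$ is Lemma~\ref{L:weak}.
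\end{proof}

\section{Closed geodesics through a point}\label{S:geod}

We first treat surfaces without very short saddle connections, using the recurrence estimates of Eskin, Mirzakhani and Mohammadi. Orbit closures of marked surfaces were used to find geodesics through given points in \cite{LMW} and \cite{NPS}. The general case is reduced to this one by collapsing short edges, a quantitative form of the degenerations in \cite{MW}. In this section $R\ge2$, and constants depend only on $g$ and $D$. The constant $C$ may change from line to line.

\subsection{Strips of triangles}
Suppose a surface is triangulated, and require closed geodesics and their cylinders to avoid the vertices. A cyclic sequence of adjacent triangles develops to a periodic strip in the plane, whose vertices are divided into left and right ones. Let $s$ be the period and $p$ a point of the strip. The strip carries a closed geodesic through $p$ with margin $m$ exactly when $s\times(w-p)\ge m$ for all left vertices $w$, and $s\times(w-p)\le-m$ for all right ones.

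A \emph{$\beta$-sliver} in a strip is a triangle with a side of length at most $\beta$, which is entered and left through its other two sides.

\begin{lemma}[Closed geodesics persist]\label{L:strip}
Let a strip carry a closed geodesic through $p$ with length at most $R$ and margin $1/R$. Suppose its triangles have sides at most $R$ and area at least $1/R$, apart from runs of boundedly many $\beta$-slivers, where $\beta\le1$. Change $p$ and the sides by $O(\beta)$, and insert or delete such runs. Then $s$ and the numbers $s\times(w-p)$ change by at most $\beta R^C$.
\end{lemma}

\begin{proof}
The geodesic stays at distance at least $R^{-2}$ from the vertices. So each passage through a triangle other than a sliver has length at least $R^{-C}$, and one period contains at most $R^C$ triangles. Each developed vertex in that period moves by at most $\beta R^C$. An inserted vertex lies within $O(\beta)$ of an old one on the same side.
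\end{proof}

\subsection{Surfaces without short saddle connections}
Let $\cH$ be a component of a stratum of area-one surfaces $Y$, with a nonempty marked set $\Sigma$ containing the zeros and one further marked point $p$. Only finitely many $\cH$ will occur for each $g$. Closed geodesics and their cylinders are required to avoid $\Sigma$. Closed geodesics through $p$ are \emph{independent} if the $D$-th powers of their classes are linearly independent in $\mathrm{Sym}^DH_1(Y\setminus\Sigma;\R)$.

Let $a_t=\mathrm{diag}(e^t,e^{-t})$, and let $A_tf(Y)$ be the average of $f(a_tr_\theta Y)$ over the rotations $r_\theta$. We use three facts from \cite{EMM}, which apply to strata with marked points as in \cite{LMW}.
\begin{itemize}
\item[(F1)] Every closed $\SL$-invariant subset of $\cH$ is a finite union of affine invariant submanifolds.
\item[(F2)] For each such submanifold $M$, and for $M=\emptyset$, there is a function $f_M:\cH\to[1,\infty]$ whose finite sublevel sets have compact closure in $\cH\setminus M$. It satisfies $f_M(gY)\le C\|g\|^Cf_M(Y)$ for $g\in\SL$, and $A_tf_M\le\frac12f_M+b$ for some $b$ and all large $t$.
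\item[(F3)] If all saddle connections of $Y$ have length at least $1/R$, then $f_\emptyset(Y)\le R^C$. On a fixed compact set, $f_M\le C\dist(\cdot,M)^{-C}$.
\end{itemize}
The first two are \cite[Theorem 2.2 and Proposition 2.13]{EMM}. The third is read off from the construction given there. Namely, $f_\emptyset$ is the function of \cite{EM} and \cite{At}. The function $f_M$ is a multiple of $f_\emptyset$, plus $f_\emptyset^{1/2}$ times a sum of negative powers of the distances to the nearby sheets of $M$.

\begin{lemma}[Polynomial return]\label{L:return}
There is $c_0>0$ with the following property. Suppose all saddle connections of $Y\in\cH$ have length at least $1/R$. Suppose $Y$ has $m$ independent closed geodesics through $p$, with length at most $R$ and margin $1/R$. Let $s_0$ be any closed geodesic through $p$. Then $Y$ has $m$ independent closed geodesics through $p$, none parallel to $s_0$, with length at most $R^C$ and margin $c_0$.
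\end{lemma}

\begin{proof}
There are finitely many possible $m$, so we fix one. Let $U_c$ be the set of surfaces having $m$ independent closed geodesics through $p$ with margin greater than $c$. It is open and $\SL$-invariant. As $c$ decreases, the complements form a decreasing family of finite unions of affine invariant submanifolds. Such a family stabilizes, since a submanifold that is lost is replaced by finitely many of smaller dimension. So there is $c_0>0$ such that $U_c=U_{c_0}=:U$ for all $c\le c_0$.

Let $f$ be the sum of $f_\emptyset$ and the functions $f_M$ for the submanifolds making up $\cH\setminus U$. Fix a large $t$, and $b\ge1$ with $A_tf\le\frac12f+b$. Let $g_l$ be a product of $l$ independent random matrices $a_tr_\theta$. Then
\begin{equation}\label{E:drift}
 \mathbb E\,f(g_lY)\le2^{-l}f(Y)+2b,
\end{equation}
and a similar inequality holds for $f_\emptyset$.

We claim that $f(Y)\le R^C$. By (F3) and the inequality for $f_\emptyset$, some $g$ with $\|g\|\le R^C$ moves $Y$ into a fixed compact set. On $gY$ the given geodesics have length at most $R^C$ and margin $1/R$. By Lemma~\ref{L:strip} they persist, with the same homology classes, on all surfaces within distance $R^{-C}$ of $gY$. Hence $\dist(gY,\cH\setminus U)\ge R^{-C}$. Now (F3) bounds $f(gY)$, and (F2) gives the claim.

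The set $\{f\le3b\}$ has compact closure in $U$. So on this set the $m$ geodesics in the definition of $U_{c_0}$ can be chosen with length at most a constant $L$. For $t$ large, averaging over $a_tr_\theta$ multiplies the function $|z|^{-1/2}$ on $\R^2$ by at most $1/2$. Also $|s_0|\ge1/R$. By \eqref{E:drift}, for some $l=O(\log R)$ there is a value $g$ of $g_l$ with
\[ f(gY)+4b\,(L/|gs_0|)^{1/2}\le3b. \]
Then $|gs_0|>L$, so $gs_0$ is not one of the $m$ geodesics on $gY$. Distinct closed geodesics through $p$ are not parallel. On $Y$ these geodesics have length at most $L\|g\|\le R^C$.
\end{proof}

\subsection{Collapsing short edges}

\begin{proof}[Proof of Theorem~\ref{T4}]
Take a Delaunay triangulation of $Z$ with vertices at the zeros. If $Z$ is a torus, use one vertex outside the given cylinder. Let $n=n(g)$ bound the number of edges.

A triangle whose circumradius $\varrho$ is large has a side of length at most $1/\varrho$ (compare \cite[\S5]{MS}). Indeed, its circumdisc is immersed, and the concentric unit disc is not embedded. So the center lies in a cylinder, which contains every parallel chord longer than its circumference. This cylinder has height at least $\varrho$, hence circumference at most $1/\varrho$. The three vertices lie in the two remaining caps of the disc, so two of them lie in the same cap. Consequently, if all sides of a triangle are at least $\rho$, where $\rho\le1$, then they are at most $C/\rho$ and its area is at least $\rho^4/C$.

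Let $J$ be a large constant, to be chosen at the end. Among the numbers $h^{J^i}$, $0\le i\le n$, choose $\rho$ so that no edge has length strictly between $\beta=\rho^J$ and $\rho$. Call an edge \emph{short} if its length is at most $\beta$. A triangle has no short side, one, or three. We call those of the first kind \emph{thick}; those of the second kind are slivers.

Starting from a side of a thick triangle, cross successive slivers through their long sides until a thick triangle is reached. This pairs the sides of the thick triangles, and paired sides agree as vectors up to $O(\beta)$. The conditions that paired sides agree exactly and that triangles close up are linear, with bounded integer coefficients. They can therefore be met by changing each side by $O(\beta)$. Gluing the modified thick triangles gives a closed translation surface, possibly disconnected. We mark its vertices.

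The point $p$ is within $O(\beta)$ of a point $p'$ in a thick triangle. To see this, note that the open disc of radius $h$ about $p$ is embedded and contains no vertex. So $p$ lies in a thick triangle or a sliver. In the second case, cross successive slivers parallel to their short sides. Either we reach a thick triangle, or we close up a loop of length $O(\beta)$ that is essential in the complement of the vertices. The latter cannot happen inside the disc.

Let $Y$ be the component of the new surface containing $p'$, and $\Sigma$ its set of vertices. The closed geodesic through $p'$ parallel to $s_0$ meets no short edge. By Lemma~\ref{L:strip} it gives a closed geodesic of $Y$ through $p'$ with margin $h/2$, which we again call $s_0$. In particular $h\le\area(Y)\le2$. All saddle connections of $Y$, with $p'$ marked, have length at least $\rho^C$.

Rescale $Y$ to area one and apply Lemma~\ref{L:return} with $m=1$ to $s_0$. This gives $m$ independent geodesics not parallel to $s_0$. If $s_0$ is independent of them, add it to the list and apply the lemma again with $m+1$. After a bounded number of steps the process stops. We obtain closed geodesics $s_1,\dots,s_r$ through $p'$ with
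\begin{equation}\label{E:span}
 [s_0]^D\in\mathrm{span}\big([s_1]^D,\dots,[s_r]^D\big).
\end{equation}
On the original scale they have length at most $\rho^{-C}$ and margin $c_0h$. They cross the cylinder of $s_0$, so $|s_0\times s_a|\ge h$.

None of the constants so far depends on $J$. We choose $J$ large enough for the errors $\beta\rho^{-C}$ in Lemma~\ref{L:strip} to be negligible. Reinserting the slivers then gives closed geodesics of $Z$ through $p$, not parallel to $s_0$, with length at most $2\rho^{-C}$ and margin $c_0h/2$. Since $\rho\ge h^{J^n}$, this proves (i).

Let $\xi_a\in\Z^n$ list the signed numbers of crossings of $s_a$ with the edges of $Y$. Its entries are bounded by $\rho^{-C}$. These coordinates embed $H_1(Y\setminus\Sigma;\R)$ in $\R^n$. The dual graph of $Y$ embeds in $Z$, so holonomy in $Z$ is a linear function on $H_1(Y\setminus\Sigma;\R)$. Let $\phi$ be any linear extension of it to $\R^n$. This gives (ii), and \eqref{E:span} gives (iii).
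\end{proof}

\section{Existence of irrational handles}\label{S:exist}

A handle is bounded by two homologous saddle connections, so it persists under small deformations. Thus $X$ has a handle as soon as some surface in its orbit closure does. The main point is to make the handle irrational.

\begin{proof}[Proof of Lemma~\ref{L:exist} for Theorem~\ref{T1}]
The unfolding $X$ consists of four copies of $Q$. It has genus $q+1$ and $q$ double zeros. It lies in the locus $\mathcal L$ of double covers of quadratic differentials on the sphere with $q$ simple zeros and $q+4$ simple poles. This locus is connected, and absolute periods are local coordinates on it.

Let $V_a$ and $V_b$ be the rational spans of the $a_i$ and of the $b_j$. By \eqref{E:ab}, each has dimension $q+1$, and multiplication embeds $V_a\otimes V_b$ in $\R$. Each side of $Q$ unfolds to a closed curve of twice its length. So holonomy identifies $H_1(X;\Q)$ with $V_a\times V_b$. All periods are integer combinations of the vectors $(a_i,0)$ and $(0,b_j)$, so \eqref{E:ab} implies \eqref{E:dio}.

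We claim that the orbit of $X$ is dense in $\mathcal L$. By \cite{EMM} its closure is an affine invariant submanifold. By \cite[Theorems 1.1 and 1.5]{Wr}, it is defined over a real number field $\mathbb K$, and $H^1(X;\mathbb C)$ is the direct sum of the Galois conjugates of its tangent space and a rational complement.

If $\mathbb K=\Q$ and the tangent space is proper, then a nonzero rational class has zero holonomy, which is false. If $\mathbb K\ne\Q$, an irrational $\lambda\in\mathbb K$ defines a rational endomorphism of homology that multiplies holonomy by $\lambda$. Then $\lambda a_1\in V_a$ and $\lambda b_1\in V_b$. Hence $\lambda a_1\otimes b_1=a_1\otimes\lambda b_1$, which forces $\lambda\in\Q$. This proves the claim.

Consider a right-angled polygon with $q$ reflex corners in which a corridor ends in a rectangular room. Let the door be a proper part of one side of the room, starting at a corner. The room unfolds to a handle, so $\mathcal L$ contains surfaces with handles. The proportion of the area in this handle is not constant. By density, $X$ has infinitely many handles, and hence one whose slit $s=(s^1,s^2)$ is neither horizontal nor vertical.

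Suppose a nonzero $z=(z^1,z^2)\in\Lambda$ is parallel to $s$. Then $z^1\otimes s^2=s^1\otimes z^2$. So $z$ is a rational multiple of $s$, as a vector and therefore as a homology class. But $s$ has zero intersection number with every class in the handle, and $z$ does not. Thus the handle is irrational.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:exist} for Theorem~\ref{T2}]
We first check that $\mathcal C$ contains a surface with a handle. Attach a torus along a closed geodesic of any surface $Y$ in the stratum with the double zero deleted. If all zeros have even order, this preserves the parity of the spin structure. Indeed, the torus contributes $1$ to the Arf invariant, and the contribution of the symplectic pair containing $s$ changes by $1$. By the classification of components \cite{KZ}, we obtain every component other than the hyperelliptic component of $\cH(2,2)$.

For $X'\in\mathcal C$, let $W(X')$ be the span of the tensors
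\[ (u\wedge v)\otimes s^2\in{\textstyle\bigwedge^2}H_1(X';\R)\otimes\mathrm{Sym}^2H_1(X';\R), \]
where $s$ is the slit of a handle and $u,v$ is a basis of the homology of that handle. Since handles persist, the set where $\dim W$ is largest is open and invariant, and $W$ is locally constant on it. This set contains $X$. By (F1), its complement has real codimension at least two. So $W(X)$ is invariant under the monodromy of $\mathcal C$, which is Zariski dense in $\mathrm{Sp}(2g,\R)$ \cite{Fi}. By Witt's theorem and continuity, $W(X)$ contains $(u\wedge v)\otimes s^2$ for all $s$ and all $u,v\in s^\perp$. Here $\perp$ refers to the intersection form $\langle\,,\rangle$.

Suppose that no handle of $X$ is irrational. Put $\Omega(u,v)=\hol(u)\times\hol(v)$. For a $\Q$-linear map $f:\R\to\Q$, let $\Omega_f$ be the alternating form equal to $f\circ\Omega$ on rational classes. For each handle, $(\Omega(u,s),\Omega(v,s))$ is a real multiple of a rational vector, and so
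\[ \Omega(u,s)\,\Omega_f(v,s)-\Omega(v,s)\,\Omega_f(u,s)=0. \]
This expression is linear in $(u\wedge v)\otimes s^2$. It therefore vanishes for all $s$ and all $u,v\in s^\perp$.

Normalize the area to be one, and write $\Omega=\langle\cdot,\Pi\,\cdot\rangle$ and $\Omega_f=\langle\cdot,M\cdot\rangle$. Then $\Pi$ is the symplectic projection with kernel $\ker(\hol)$, and $M$ is rational and self-adjoint. We have shown that $s$, $\Pi s$ and $Ms$ are linearly dependent for every $s$. Hence $(1-\Pi)Ms$ is always parallel to $(1-\Pi)s$. As $\ker\Pi$ has dimension at least two, it follows that $(1-\Pi)M=\beta(1-\Pi)$ for a scalar $\beta$. By self-adjointness,
\[ M=\alpha\Pi+\beta(1-\Pi). \]
The form $\Omega$ is a real combination of the $\Omega_f$, so $\alpha\ne\beta$ for some $f$.

If $\alpha$ is rational, then so is $\Pi$, and $X$ covers a torus. Otherwise $\alpha$ and $\beta$ are Galois conjugates and have the same multiplicity. Then $g=2$ and $X$ is an eigenform for real multiplication. In neither case is the orbit of $X$ dense; see \cite{Mc} for the second.
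\end{proof}

\begin{remark}
Theorem~\ref{T3} also applies to billiards with arbitrary rational angles. Let $Q_0$ be as in Theorem~\ref{T1}, with algebraic vertices. The irrational handle found above may be taken invariant under the hyperelliptic involution, as it is in the model. The periodic trajectories next to it hit some wall of $Q_0$. So a short segment of that wall has both preimages outside the closed handle.

Attach any rational polygon with algebraic vertices to $Q_0$ through a door in this segment. The unfolding of the new table contains the same handle and has algebraic periods. Its nonergodic directions therefore have Hausdorff dimension $1/2$.
\end{remark}

\end{document}
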